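\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Exponentially small capture of fast solitons]{Exponentially small capture of fast solitons by attractive delta impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A soliton of the Gross-Pitaevskii equation with velocity $v$ strikes an attractive delta potential of strength $q=-\alpha v$. We prove that the mass which stays at the impurity as $t\to\infty$ equals $(C(\alpha)+o(1))\,v\,e^{-\pi(v^2+q^2)/2v}$ for large $v$, where $C$ is continuous and is positive for almost every $\alpha$. This establishes the exponential trapping law observed numerically by Holmer, Marzuola and Zworski, with its exact rate. The proof rests on an exact reduction of the dynamics at the impurity to a semilinear heat equation, which we solve in complex time.
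\end{abstract}

\maketitle

\section{Introduction}

The Gross-Pitaevskii equation with a point impurity,
\begin{equation}\label{nls}
i\partial_tu+\tfrac12\partial_x^2u-q\delta_0(x)u+|u|^2u=0,\qquad u(x,0)=e^{ivx}\sech(x-x_0),
\end{equation}
describes, for $x_0\ll-1$ and $v>0$, the collision of a soliton with a defect (see Cao-Malomed \cite{CaM} and Goodman-Holmes-Weinstein \cite{GHW}). Its solution is global and bounded in $H^1$. When $q<0$ the defect carries the standing waves $e^{i\lambda^2t/2}Q_\lambda$, where
\[
Q_\lambda(x)=\lambda\sech\big(\lambda|x|+\tanh^{-1}(|q|/\lambda)\big),\qquad \|Q_\lambda\|_{L^2}^2=2(\lambda-|q|),\qquad\lambda>|q|.
\]
We set $Q_{|q|}=0$. Part of the soliton may be captured by one of these states, and the question is how much.

For $q>0$ and large $v$, Holmer-Marzuola-Zworski \cite{HMZ} showed that the soliton splits according to the linear scattering matrix. Datchev-Holmer \cite{DH} proved the same for $q<0$, and Hogan-Murphy \cite{HM} treated transmission through regular potentials. The main regime is $|q|\sim v$, where the splitting is nontrivial. There the result of \cite{DH} bounds the trapped wave by $O(v^{-5/6+})$ in $L^2$, up to times of order $\log v$. The computations of \cite{HMZ2} point to something much stronger. For fixed $\alpha=|q|/v$ they were fitted to the law
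\begin{equation}\label{conj}
\tfrac12\lim_{t\to\infty}\int_{-1/2}^{1/2}|u(x,t)|^2\,dx\sim d(\alpha)e^{-f(\alpha)v}.
\end{equation}
Datchev and Holmer noted the gap between their estimate and \eqref{conj}, and expected the exponential law to be the true one.

Two results reach $t=\infty$. Deift-Park \cite{DP} use inverse scattering for even data, for which the equation is integrable; the data in \eqref{nls} are not even. Cuccagna-Maeda \cite{CuM} prove that every solution which is small in $H^1$ selects a standing wave. After rescaling this applies to \eqref{nls}, but it gives no decay in $v$ of the selected mass, and does not tell whether that mass is zero.

We determine the captured mass to leading order.

\begin{thm}\label{th1}
There is a continuous function $\Theta:(0,\infty)\to[0,\infty)$ with the following property. Let $q=-\alpha v$ with $\alpha$ in a compact subset of $(0,\infty)$, and let $x_0\le-(1+\alpha^2)v$. If $v$ is large, there are $\lambda\ge|q|$ and a real function $\gamma(t)$ such that
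\[
e^{-i\gamma(t)}u(\cdot,t)\to Q_\lambda\quad\text{locally uniformly as }t\to+\infty,
\]
and, uniformly in $\alpha$ and $x_0$ as $v\to\infty$,
\begin{equation}\label{main}
\|Q_\lambda\|_{L^2}^2=\Big(\frac{\Theta(\alpha)^2}{\alpha}+o(1)\Big)\,v\,\exp\Big(-\frac\pi2\,\frac{v^2+q^2}{v}\Big).
\end{equation}
\end{thm}

\begin{thm}\label{th2}
The closed set $\{\alpha:\Theta(\alpha)=0\}$ has Lebesgue measure zero.
\end{thm}

Thus the trapped mass is exponentially small for every $\alpha$. For $\alpha$ in an open set of full measure, every sufficiently fast soliton leaves a nonzero standing wave behind, and \eqref{conj} holds with
\[
f(\alpha)=\tfrac\pi2(1+\alpha^2)
\]
and with an extra factor $v$ on the right. The fit in \cite[Table 2]{HMZ2} used $2\le v\le5$. On that range the factor $v$ lowers the apparent rate by between $0.2$ and $0.5$, which is what one sees:
\[
\begin{array}{l|ccccc}
\alpha&0.6&0.8&1.0&1.2&1.4\\\hline
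\frac\pi2(1+\alpha^2)&2.14&2.58&3.14&3.83&4.65\\
\text{fitted rate}&1.91&2.36&2.93&3.58&4.31
\end{array}
\]
We do not know whether $\Theta$ has any zeros, and we do not treat the limits $\alpha\to0,\infty$. The hypothesis on $x_0$ makes the initial overlap with the bound state, which is about $e^{x_0}$, negligible.

The exponent has a simple origin. The value of the free soliton at $x=0$ oscillates with frequency $v^2/2$ and has poles at distance $\pi/2v$ from the real $t$ axis, while the bound state has frequency $-q^2/2$. There are two obstacles to a proof. First, the outgoing waves are large and may contain solitons, yet their effect at the origin must be controlled for all time with exponential accuracy. Second, the nonlinearity is not small near the poles, so $\Theta$ is determined by a fully nonlinear problem.

To handle the first obstacle we use that \eqref{nls} is the integrable equation of Zakharov-Shabat \cite{ZS} on each half-line. The Weyl function of each half-line obeys a Riccati equation in $t$ whose coefficients involve only the values of $u$ and $\partial_xu$ at the origin. This evolution law is known (see \cite{FKRS}) and is a form of the global relation of \cite{BFS,FIS}. We write the Weyl function as a Laplace transform, as Simon does in \cite{Si}, but along a ray rotated by $\pi/4$, as in complex scaling \cite{AC}. The Riccati equation then becomes a \emph{heat} equation with a convolution nonlinearity. Its solution is small, because the poles that represent outgoing solitons lie outside the half-plane of the transform.

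For the second obstacle we pass to complex time and to an inner equation at the pole. This idea comes from the theory of exponentially small splitting of Lazutkin and Segur-Kruskal; see \cite{SK,Ge}, and \cite{GGSZ} for a rigorous application to a wave equation. To prove Theorem \ref{th2} we continue the inner problem to complex $q$. As $q\to iv$ it reduces to an ordinary differential equation whose Stokes constant is a nonzero multiple of $\sin(\pi\sqrt3/2)$.

The linear estimates are in \S\ref{S2}. In \S\ref{S3} we derive the heat equation and split the proof of Theorem \ref{th1} into three phases, carried out in \S\ref{S4}--\ref{S6}. Theorem \ref{th2} is proved in \S\ref{S7}.

\section{Heat flow with a delta function}\label{S2}

Put $\varrho=e^{-i\pi/4}$ and $\Omega=\{p:\Re(\varrho p)>0\}$. To a function $K$ on $\RR$ we associate the pair
\[
\hat K_\pm(p)=\varrho\int_0^\infty e^{-\varrho pr}K(\pm r)\,dr,\qquad p\in\Omega.
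\]
For example, $e^{-\varrho k|r|}$ has transform $1/(p+k)$. For fixed $\sigma\in(\frac12,1)$ and for $a\ge1$, let
\[
\|K\|_a=\sup_r\,(a+r^2)^\sigma|K(r)|,\qquad\|K\|_{a,1}=\|K\|_a+\|K'\|_a.
\]
The second norm is used for continuous functions which are $C^1$ on each closed half-line. We identify a function on a half-line with its transform and use the same norm for both. Products of transforms correspond to convolutions. The quotient $(\hat K_+(p)-\hat K_+(k))/(p-k)$ is the transform of $-\varrho\int_0^\infty e^{-\varrho kr'}K(r+r')dr'$. Hence, uniformly in $a$ and for $k$ in compact subsets of $\Omega$,
\begin{equation}\label{alg}
\begin{gathered}
\|n_1n_2\|_a\lesssim a^{\frac12-\sigma}\|n_1\|_a\|n_2\|_a,\qquad|n(k)|\lesssim a^{-\sigma}\|n\|_a,\qquad\|(p+k)^{-1}\|_a\lesssim a^\sigma,\\
\Big\|\frac n{p+k}\Big\|_a+\Big\|\frac{n-n(k)}{p-k}\Big\|_a\lesssim\|n\|_a,\qquad\|p\hat K_\pm-K(0)\|_a\le\|K'\|_a.
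\end{gathered}
\end{equation}

Let $h=\varrho b$ be a nonzero complex number and $L=\frac12\partial_r^2+h\delta_0$. With $n_\pm=\hat K_\pm$, the equation $\partial_tK=LK+hs(t)\delta_0+\frac1{2i}F$ is equivalent to
\begin{equation}\label{peq}
2i\partial_tn_\pm=p^2n_\pm-pK(0)+G^0_\pm+\hat F_\pm,\qquad G^0_++G^0_-=2b(K(0)+s),
\end{equation}
where $G_\pm^0=\mp\varrho^{-1}K'(0^\pm)$.

Fix $\vartheta\in[\frac{3\pi}4,\frac{7\pi}8]$ with $|\arg h|\ne\vartheta/2$, and let $e_h=e^{-h|r|}$. If $|\arg h|<\vartheta/2$, let $PK=h\,e_h\int e_hK$ be the spectral projection for the eigenvalue $h^2/2$ of $L$. Otherwise let $P=0$. Put $U(\tau)=e^{\tau L}(1-P)$.

\begin{lem}\label{heat}
The following hold for $|\arg\tau|\le\pi/8$, locally uniformly in $h$.

\emph{(i)} $\|U(\tau)K\|_{a+|\tau|}\lesssim(1+|\tau|^{-1/2})\|K\|_a$ and $\|\partial_rU(\tau)K\|_{a+|\tau|}\lesssim|\tau|^{-1/2}\|K\|_a$.

\emph{(ii)} If $K=\delta_0$ or $|K|\le e^{-c|r|}$, then for $j=0,1$
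\[
|\partial_r^jU(\tau)K(r)|\lesssim(1+|\tau|+r^2)^{-1-j/2}+e^{-c'|r|}\,\mathsf k(|\tau|,r),
\]
where $\mathsf k(\tau,r)$ vanishes for $\tau>1$ and $\sup_r\int_0^1\mathsf k\,d\tau<\infty$.

\emph{(iii)} For $0<\tau\le1$, $\|U(\tau)K\|_{a,1}\lesssim\|K\|_{a,1}$.
\end{lem}

\begin{proof}
The kernel of $(\lambda-L)^{-1}$ is that of the Dirichlet problem on $\RR\setminus\{0\}$ plus $e^{-\sqrt{2\lambda}(|r|+|r'|)}/(\sqrt{2\lambda}-h)$. Move the inversion contour to the rays $\arg\lambda=\pm\vartheta$. The residue, if there is one, is $e^{\tau L}P$. So $U(\tau)$ has kernel $\mathcal D(\tau,r,r')+R(\tau,|r|+|r'|)$, where $\mathcal D$ is the Dirichlet heat kernel and $R$ is the integral over the rays. With $\varsigma=|\tau|^{1/2}+r$ for $r>0$,
\begin{gather*}
|\partial_r^j\mathcal D|\lesssim|\tau|^{-\frac{1+j}2}\min(1,|r'||\tau|^{-1/2})e^{-c(r-r')^2/|\tau|},\\
|\partial_r^jR(\tau,r)|\lesssim\int_0^\infty\frac{x^{1+j}}{1+x}e^{-c(x^2|\tau|+xr)}dx\lesssim\varsigma^{-1-j}(1+\varsigma)^{-1}.
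\end{gather*}
For $\mathcal D$, the region $|r'|\ge|\tau|^{1/2}$ in (i) is immediate. The remaining region is handled by $|\tau|^{-1}\int_0^{|\tau|^{1/2}}r'(a+r'^2)^{-\sigma}dr'\lesssim(a+|\tau|)^{-\sigma}$, which holds because $\sigma<1$. For $R$ and $\varsigma\ge1$ use
\[
\int_0^\infty(\varsigma+r')^{-2}(a+r'^2)^{-\sigma}dr'\lesssim\min(a^{-\sigma},\varsigma^{-2}).
\]
For $\varsigma\le1$ the kernels $\partial_r^jR$ have $L^1_{r'}$ norm $O(|\tau|^{-1/2})$. This proves (i).

The same kernel bounds give (ii), except for $K=\delta_0$, $j=1$, $\varsigma\le1$. There we use $\partial_rR+hR=-(2\pi)^{-1/2}r\tau^{-3/2}e^{-r^2/2\tau}$. Finally, (iii) follows from (ii) and
\[
e^{\tau L}K=e^{\tau\partial_r^2/2}K+h\int_0^\tau(e^{\tau'\partial_r^2/2}K)(0)\,e^{(\tau-\tau')L}\delta_0\,d\tau'.\qedhere
\]
\end{proof}

We need two Duhamel estimates. In both, $a=a(t)=1+|t|$.

\begin{prop}\label{duh}
\emph{(a)} Let $\sigma=0.9$. If $|s|\le a^{-0.95}$ and $\|F\|_a\le a^{-1.3}$ on $(-\infty,t]$, then
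\[
\Big\|\int_0^\infty U(\tau)(s\delta_0+F)(t-\tau)\,d\tau\Big\|_{a(t),1}\lesssim1.
\]
\emph{(b)} Let $\sigma=0.55$ and $t\ge0$. Call $F$ \emph{admissible of size $\Lambda$} if $a^{1.05}F/\Lambda$ is the sum of a function with $\|\cdot\|_a\lesssim1$, a function which is $O(e^{-c|r|})$, and a bounded multiple of $\delta_0$. For such $F$, the function $K=U(t)K_0+\int_0^tU(\tau)F(t-\tau)d\tau$ satisfies
\[
\|K\|_a+a^{1/2}\|K'\|_a\lesssim\|K_0\|_{1,1}+\Lambda.
\]
\end{prop}

\begin{proof}
We use $a(t)\le a(t-\tau)+\tau$ throughout. The terms involving $\mathsf k$ are harmless, since $a(t-\tau)\sim a(t)$ for $\tau\le1$.

In (a), the $F$ term is bounded by Lemma \ref{heat}(i), because $a^{-1.3}$ is bounded and integrable. For the $s$ term, write $a'=a(t-\tau)$. Then
\[
(1+\tau+r^2)^{-1}a'^{-0.95}\lesssim(a(t)+r^2)^{-0.9}\big[(1+\tau)^{-0.1}a'^{-0.95}+(1+\tau)^{-1}a'^{-0.05}\big],
\]
and the bracket has bounded integral by H\"older's inequality.

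In (b), $K_0$ and the first kind of source are covered by Lemma \ref{heat}(i), (iii) and $\int_0^t\tau^{-1/2}a(t-\tau)^{-1.05}d\tau\lesssim a^{-1/2}$. For the other two kinds use (ii). The range $\tau>t/2$ contributes $O((a+r^2)^{-1-j/2})$. The range $\tau<t/2$ contributes $O(a^{-1.05}(\log2a)^{1-j}\min(1,a/r^2))$. Both are $O(a^{-j/2}(a+r^2)^{-0.55})$.
\end{proof}

\section{Soliton scattering}\label{S3}

Put
\[
\eps=1/v,\qquad t_0=vx_0,\qquad\omega=\tfrac12(1-\eps^2),\qquad b=i\alpha,\qquad\xi=\omega-\tfrac12b^2.
\]
Up to a constant phase, the solution of \eqref{nls} is $v\,u(vx,v^2t+t_0)$, where from now on $u$ denotes the solution of
\[
i\partial_tu+\tfrac12\partial_x^2u+\alpha\delta_0u+|u|^2u=0,\qquad u(x,t_0)=\eps e^{ix-i\omega t_0}\sech\eps(x-t_0).
\]
Masses in the original variables are $v$ times those in the new ones. We also write
\[
S(t)=\eps\sech\eps t,\qquad T(t)=\eps\tanh\eps t.
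\]
For the moment a tilde denotes complex conjugation with $p$ treated as real, so that $\tilde n(p)=\overline{n(\bar p)}$.

\subsection*{The heat equation}
Let $\varphi\in H^1(0,\infty)$ and $\Im p\ge p_0$, where $p_0\ge3$ is large in terms of $\|\varphi\|_{H^1}$. Iterating $m(x)=-i\int_0^\infty e^{ipy}(\varphi-\bar\varphi m^2)(x+y)dy$ gives the unique solution of
\begin{equation}\label{xric}
i\partial_xm=pm-\varphi+\bar\varphi m^2
\end{equation}
in the unit ball of $H^1$. It is holomorphic in $p$. An integration by parts gives $\sup_x|m|\lesssim1/|p|$, and $pm(0,p)\to\varphi(0)$ as $|p|\to\infty$. We call $m(0,p)$ the \emph{Weyl function} of $\varphi$. If $\varphi$ is the restriction of a soliton, then $-(\log\varphi)''=|\varphi|^2$, and therefore $m=\varphi/(p-i\varphi'/\varphi)$.

We will express the Weyl functions of $u_\pm(x,t)=u(\pm x,t)$ through a function $K(r,t)$ and two scalars $s(t)$, $k(t)$. With the notation of \eqref{peq}, set
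\begin{equation}\label{defs}
\begin{gathered}
m_\pm=n_\pm+\frac s{p\pm k},\qquad f=K(0)+s,\qquad G_\pm=G_\pm^0\pm ks,\qquad c_\pm=p\tilde f-\tilde G_\pm,\\
A=\big(\tilde fs-2f\tilde f+2(c_-n_-)(k)\big)s,\qquad B=c_-(k)s,\\
N_\pm=-2f\tilde fm_\pm+c_\pm m_\pm^2-\frac A{p\pm k}\pm\frac{Bs}{(p\pm k)^2}.
\end{gathered}
\end{equation}
The choice of $A$ and $B$ removes the pole of $N_-$ at $p=k$:
\begin{equation}\label{Nminus}
N_-=-2f\tilde fn_-+c_-n_-^2+2s\,\frac{c_-n_--(c_-n_-)(k)}{p-k}.
\end{equation}
So for $|k-1|\le\frac12$ the pair $N_\pm$ is the transform of a function $N$. Consider the system
\begin{equation}\label{sys}
\partial_tK=LK+hs\delta_0+\tfrac1{2i}N,\qquad2i\dot s=k^2s+A,\qquad2i\dot k=B,
\end{equation}
with $K=0$, $s=e^{-i\omega t_0}S(t_0)$ and $k=1-iT(t_0)$ at $t=t_0$. By \eqref{alg} and Lemma \ref{heat} it has a unique local solution, which is continuous in $\|\cdot\|_{1,1}$ for $t>t_0$. The solution continues as long as $\|K\|_{1,1}+|s|$ stays bounded and $|k-1|\le\frac12$.

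\begin{prop}\label{weyl}
As long as this solution exists, $m_\pm(t,p)$ is the Weyl function of $u_\pm(\cdot,t)$ for $\Im p$ and $\Re(\varrho p)$ large.
\end{prop}

\begin{proof}
By \eqref{peq} and \eqref{sys},
\begin{equation}\label{tric}
2i\partial_tm_\pm=(p^2-2f\tilde f)m_\pm-(pf-G_\pm)+c_\pm m_\pm^2,\qquad G_++G_-=2bf.
\end{equation}
Let $m^u_\pm$ be the Weyl functions, $f^u=u(0,t)$ and $G^u_\pm=-i\partial_xu_\pm(0,t)$. At $t_0$ we have $m^u_\pm=m_\pm$. We show that these quantities also solve \eqref{tric}, and then prove uniqueness. We work on a compact time interval.

\emph{Step 1.} The functions $\partial_xu_{\rm odd}$ and $(\partial_x+\alpha\operatorname{sgn}x)u_{\rm even}$ solve the free Schr\"odinger equation on $\RR$ with data in $L^2$ and source in $L^\infty_tL^2_x$. By the Strichartz estimate they belong to $L^4_tC_0(\RR)$, and the second is odd. Hence $G^u_\pm\in L^4_t$ and $G^u_++G^u_-=2bf^u$.

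Let $\varphi(x,t)$ be a one-sided mollification of $u_\pm$ in $x$, and put $\mathcal R=i\varphi_t+\frac12\varphi_{xx}+|\varphi|^2\varphi$. For the solution $m$ of \eqref{xric}, a computation shows that
\[
\Delta=2im_t-(p^2-2|\varphi|^2)m+(p\varphi+i\varphi_x)-(p\bar\varphi-i\bar\varphi_x)m^2
\]
satisfies $i\Delta_x=(p+2\bar\varphi m)\Delta-2(\mathcal R+\bar{\mathcal R}m^2)$. Since $\Delta$ is bounded in $x$, we get $|\Delta|\lesssim\sup|\mathcal R|$. This tends to zero with the mollification parameter. So $m^u_\pm$ solves \eqref{tric} for $\Im p\ge p_0$.

\emph{Step 2.} Equation \eqref{tric} is the equation for $\psi_1/\psi_2$, where (omitting the index $\pm$)
\begin{equation}\label{lax}
2i\dot\psi_1=(p^2-f\tilde f)\psi_1-(pf-G)\psi_2,\qquad2i\dot\psi_2=f\tilde f\psi_2-c\psi_1.
\end{equation}
Solve \eqref{lax} with coefficients $f^u,G^u$ and data $(m^u(t_0),1)$. In the sector $-\frac\pi4\le\arg(p-ip_0)\le0$, the solution is holomorphic and $O(e^{C|p|^2})$. On the upper edge we know that $pm^u$ is bounded and tends to $f^u$. The same holds on the lower edge, by Duhamel's formula for \eqref{tric}, because there $\Re(-ip^2)\sim-|p|^2$. Hence $\psi_2=\exp\frac1{2i}\int(|f^u|^2-c^um^u)dt\to1$ and $p\psi_1=O(1)$ on both edges. By the Phragm\'en-Lindel\"of theorem this holds throughout the sector. Therefore $m^u_\pm$ is holomorphic, is $O(1/|p|)$, and solves \eqref{tric}, in some half-plane $\Re(\varrho p)\ge p_1$.

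\emph{Step 3.} By the Paley-Wiener theorem, $m^u_\pm-m_\pm$ is the transform of a function $W$ which is bounded in $\mathcal H=L^2(e^{-2p_1|r|}dr)$. By \eqref{tric}, $W$ is a weak solution of $\partial_tW=LW+F$ with $W(t_0)=0$, where $F$ comes from the difference of the cubic terms. Thus
\[
\|F\|_{\mathcal H}\lesssim\mathsf d:=\|W\|_{\mathcal H}+|f^u-f|+\sum_\pm|G^u_\pm-G_\pm|.
\]
Testing against the backward heat flow shows that $W$ is given by Duhamel's formula. Comparison with \eqref{peq} then identifies $f^u-f$ with $W(0)$ and $G^u_\pm-G_\pm$ with $\mp\varrho^{-1}W'(0^\pm)$. The short time Gaussian bounds for the kernel of $e^{\tau L}$ and its gradient give $\mathsf d(t)\lesssim\int_{t_0}^t(t-t')^{-3/4}\mathsf d(t')dt'$. Hence $\mathsf d=0$.
\end{proof}

\subsection*{The incoming soliton}
The soliton is represented by the pole of $m_-$ at $k$, whose motion can be integrated. For a function $F$ of $p$ and $p_\pm=1\pm i\eps$, define $[F]_0$ and $[F]_1$ by $F(p_\pm)=[F]_0\pm i\eps[F]_1$. When $\eps=0$ these mean $F(1)$ and $F'(1)$. Let
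\begin{equation}\label{theta}
\Xi=-2f\tilde f+c_-n_-+\tilde c_-\tilde n_-+\tilde fs+f\tilde s,\qquad2i\dot\theta_j=[\Xi]_j\quad(j=0,1),
\end{equation}
with $\theta_j(t_0)=0$. We pass to a rotating frame by multiplying $K$ and $s$ by $e^{i\omega t}$. This leaves \eqref{defs} and \eqref{theta} unchanged, and gives
\begin{equation}\label{Keq}
\partial_tK=(L+i\omega)K+hs\delta_0+\tfrac1{2i}N.
\end{equation}

\begin{lem}\label{pole}
In the rotating frame, let $l_j=e^{-\theta_0}[n_-]_j$, $\tilde l_j=e^{\theta_0}[\tilde n_-]_j$, $\sS=S(t+i\theta_1)$ and $\sT=T(t+i\theta_1)$. Then
\begin{equation}\label{sk}
\begin{gathered}
k=1-i\sT+\sS\big(\tilde l_0+(1-\tilde k)\tilde l_1\big),\qquad\tilde k=1+i\sT+\sS\big(l_0+(1-k)l_1\big),\\
s=e^{\theta_0}\sS\Big(1+\sS l_1+\big(\tilde l_0+(1-\tilde k)\tilde l_1\big)(l_0-i\sT l_1)\Big).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Work first in the original frame. Let $2i\dot\varphi=f\tilde f-c_-n_--\tilde fs$ and $\varphi(t_0,p)=0$, so that $\theta_j=[\tilde\varphi-\varphi]_j$. By \eqref{tric} and $2i\dot k=B$, the vector
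\[
\psi=e^\varphi\big(s+(p-k)n_-,\ p-k\big)
\]
solves \eqref{lax} with $G=G_-$. So does $\psi^\sharp=e^{-ip^2t/2}(-\tilde\psi_2,\tilde\psi_1)$. At $p=p_\pm$ one checks that $\psi=\pm i\psi^\sharp$ at time $t_0$, hence at all times. With $t'=t+i\theta_1$, this reads in the rotating frame
\begin{align*}
e^{-\theta_0}s+(p_\pm-k)(l_0\pm i\eps l_1)&=\mp ie^{\pm\eps t'}(p_\pm-\tilde k),\\
e^{\theta_0}\tilde s+(p_\pm-\tilde k)(\tilde l_0\pm i\eps\tilde l_1)&=\mp ie^{\mp\eps t'}(p_\pm-k).
\end{align*}
The parts which are odd in $\pm$ give the formulas for $\tilde k$ and $k$. The even part of the first line then gives
\[
e^{-\theta_0}s=\sS+i\sT(l_0+(1-k)l_1)-(1-k)l_0+\eps^2l_1.
\]
Insert the formula for $k$ and use $\sS^2+\sT^2=\eps^2$.
\end{proof}

Equations \eqref{theta} and \eqref{Keq}, together with the tilde of \eqref{Keq}, now form a closed system for
\[
X=(K,\tilde K,\theta_0,\theta_1),
\]
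in which $s,\tilde s,k,\tilde k$ are \emph{defined} by \eqref{sk} and its tilde. We call it the \emph{reduced system}. When time or parameters are complex we regard $\tilde K$ as an independent unknown. The tilde of a formula is then obtained by exchanging quantities with their tildes, reversing the signs of $i$, $b$ and $\theta_j$, and leaving $t,p,\xi,S,T$ alone. In particular $\tilde h=-\bar\varrho b$.

Write $PK=ze_h$, so that $z=b(n_++n_-)(b)$ and
\begin{equation}\label{zeq}
\dot z=i\xi z-ib^2s+\tfrac b{2i}(N_++N_-)(b).
\end{equation}

\subsection*{The three phases}
Fix a large number $\kappa$ and put
\[
\eta=\kappa^{-0.05},\qquad Y=\frac\pi{2\eps}-\kappa,\qquad E=e^{-\xi Y},\qquad t_1=1/E.
\]
Implicit constants in the three phases do not depend on $\eps$, $\kappa$ or $x_0$. The symbol $o(1)$ refers to $\eps\to0$ with $\kappa$ fixed.

\medskip\noindent\textbf{Phase 1 (Complex time).} We add to the reduced system a source which prevents capture, and solve in the strip $|\Im t|<Y$. The required strength $\beta(\eps,\alpha,\kappa)$ of the source is continuous in $(\eps,\alpha)$ up to $\eps=0$.

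\medskip\noindent\textbf{Phase 2 (Interaction).} Comparing with that solution, we show that the solution of \eqref{sys} exists up to time $t_1$, and that
\begin{equation}\label{ph2}
|z(t_1)|=E\big(|\beta|(1+O(\eta^{1/2}))+o(1)\big).
\end{equation}

\medskip\noindent\textbf{Phase 3 (Post-interaction).} The solution is global, and
\begin{equation}\label{ph3}
z_\infty:=\lim_{t\to\infty}|z(t)|=|z(t_1)|+o(E).
\end{equation}
Up to a phase, $u$ converges locally uniformly to the standing wave $Q$ with $Q(0)=z_\infty$.

\medskip
These statements imply Theorem \ref{th1}. Indeed, with $\Theta_\kappa(\alpha)=e^{(1+\alpha^2)\kappa/2}|\beta(0,\alpha,\kappa)|$ they give
\[
e^{\frac\pi4(1+\alpha^2)v}z_\infty=\Theta_\kappa(\alpha)(1+O(\eta^{1/2}))+o(1).
\]
The left side does not depend on $\kappa$. Hence $\Theta_{\kappa'}=\Theta_\kappa(1+O(\eta^{1/2}))$ for $\kappa'\ge\kappa$. So $\Theta_\kappa$ converges locally uniformly to a continuous function $\Theta$, with
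\begin{equation}\label{Theta}
\Theta=\Theta_\kappa(1+O(\eta^{1/2})),
\end{equation}
and $e^{\frac\pi4(1+\alpha^2)v}z_\infty\to\Theta$. In the original variables $Q$ has mass $2v(\sqrt{\alpha^2+z_\infty^2}-\alpha)$, which gives \eqref{main}.

\section{Phase 1}\label{S4}

We treat two cases together. The second is the limit of the first near the pole $-i\pi/2\eps$ of $S$, with complex $\xi$ allowed for use in \S\ref{S7}.

\begin{itemize}
\item[(A)] $0<\eps\le1/\kappa$, $\alpha$ lies in a compact subset of $(0,\infty)$, $t_*=-iY$, and $D=\{|\Im t|<Y\}$.
\item[(B)] $\eps=0$, $\omega=\frac12$, $S=i/t$, $T=1/t$, $t_*=i\kappa$, and $D=\{\Im(\xi(t-t_*))>0\}$. Here $\xi$ lies in a compact subset of
\[
\Sigma=\{-\tfrac\pi4\le\arg\xi\le0\}\setminus[0,\tfrac12],
\]
and $b=\sqrt{1-2\xi}$ with $0<\arg b\le\frac\pi2$.
\end{itemize}
Case (B) with $\xi=\frac12(1+\alpha^2)$ is what we mean by the parameters $(0,\alpha)$. Put
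\[
\zeta=\xi(t-t_*),\quad a=1+|\Re t|,\quad\sigma=0.9,\quad|X|_t=\|K\|_{a,1}+\|\tilde K\|_{a,1}+|\theta_0|+|\theta_1|.
\]
Let $\chi=c_0\xi e^{0.99i\zeta}(\zeta+i)^{-2}$. The absolute constant $c_0$ is chosen so that $\int e^{-i\zeta}\chi\,dt=1$ along the lines $\Im\zeta=\text{const}>0$. Let $\tilde\chi(t)=\overline{\chi(\bar t)}$ in case (A). The \emph{modified system} is the reduced system with $\beta\chi e_h$ subtracted from the right side of \eqref{Keq}. In case (A) only, we also subtract $\tilde\beta\tilde\chi e_{\tilde h}$ in the equation for $\tilde K$.

\begin{prop}\label{aux}
For large $\kappa$ there is exactly one choice of the constants for which the modified system has a holomorphic solution $X^*$ on $D$ with $|X^*|_t\le\eta^{1/2}$ and $\theta_j\to0$ as $\Re t\to-\infty$. This solution is unique, and $|X^*|_t+|\beta|\lesssim\eta$. In case (A), $\tilde\beta=\bar\beta$, and $\beta$ is continuous in $(\eps,\alpha)$ up to $\eps=0$. In case (B), $\beta$ is continuous in $\xi$ and holomorphic in the interior.
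\end{prop}

The term $s$ in \eqref{zeq} decays only like $1/t$, so we first remove its main part $s_*=e^{\theta_0}S$. Since $S'=-TS$, the function $w=z-b^2s_*/\xi$ satisfies $\dot w=i\xi w+\phi$ for the reduced system, where
\[
\phi=-ib^2(s-s_*)-\frac{b^2}\xi\Big(\frac{[\Xi]_0}{2i}-T\Big)s_*+\frac b{2i}(N_++N_-)(b).
\]

\begin{lem}\label{nonlin}
For $t\in D$ and $|X|_t\le1$, the quantities $s,N,[\Xi]_j,\phi$ are holomorphic in $(t,X)$. With $\eta_X=\eta+|X|_t^2$,
\[
|s|+|s_*|\lesssim\eta a^{-0.95},\quad\|N\|_a\lesssim\eta_Xa^{-1.3},\quad|[\Xi]_j|\lesssim\eta_Xa^{-1.8},\quad|\phi|\lesssim\eta_Xa^{-1.95}.
\]
Also $|\phi|\lesssim a^{-2.7}+|S|$. The same holds for the tilde quantities.
\end{lem}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition \ref{aux}]
Choose $\vartheta$, locally in $\xi$, so that \S\ref{S2} applies to both $h$ and $\tilde h$. Since $|\arg h|\le\pi/4$, we always have $P\ne0$. For nonreal $\xi$ the projection $\tilde P$ may vanish, and then $\tilde z$ is absent. A solution in the stated class satisfies
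\begin{equation}\label{int}
\begin{gathered}
(1-P)K(t)=\int_0^\infty e^{i\omega\tau}U(\tau)\big(hs\delta_0+\tfrac1{2i}N\big)(t-\tau)\,d\tau,\\
\theta_j(t)=\frac1{2i}\int_0^\infty[\Xi]_j(t-\tau)\,d\tau,\qquad z(t)=\frac{b^2}\xi s_*+\int_{-\infty}^te^{i\xi(t-t')}(\phi-\beta\chi)\,dt',
\end{gathered}
\end{equation}
with $\beta=\int e^{-i\zeta}\phi\,dt$, together with the tilde equations. The integrals of $\phi$ are taken along lines $\Im\zeta=\text{const}$. The first formula holds because $U(\tau)K(t-\tau)\to0$ as $\tau\to\infty$. The formulas for $z$ and $\beta$ hold because $w$ tends to zero at both ends of each such line. Conversely, a solution of these integral equations solves the modified system.

Let $X$ be holomorphic on $D$ with $|X|_t\le2\eta^{1/2}$, and insert it on the right. By Cauchy's theorem $\beta$ does not depend on the line, and letting $\Im\zeta\to0$ gives $|\beta|\lesssim\eta$. By the choice of $\beta$, the last integral in \eqref{int} also equals $-\int_t^\infty$, so it is $O(\eta a^{-0.95})$. The same applies to $\tilde z$. In case (B) no constant $\tilde\beta$ is needed, since $\int e^{i\zeta}\tilde\phi\,dt=0$, as one sees by letting $\Im\zeta\to\infty$.

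With Proposition \ref{duh}(a), it follows that the right sides of \eqref{int} have norm $O(\eta)$. They depend holomorphically on $X$. By Cauchy's estimate they define a contraction, with constant $O(\eta^{1/2})$, of the ball $\sup|X|_t\le\eta^{1/2}$. This gives existence and uniqueness. In particular the choice of $\vartheta$ plays no role, and in case (A) conjugation symmetry gives $\tilde\beta=\bar\beta$.

Finally, use $\zeta$ as the time variable. In case (B) the domain is the upper half-plane. As $\eps\to0$, the domains of case (A) exhaust it, $S$ and $T$ converge to those of case (B), and $\tilde\chi\to0$ locally uniformly. By dominated convergence each Picard iterate, and its $r$ derivative, has the asserted dependence on the parameters at each $(\zeta,r)$. The iterates converge uniformly in the parameters.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nonlin}]
Let $d=\kappa+|\Re t|$, so that $d^{-1}\le\eta a^{-0.95}$. Within distance $1$ of $D$,
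\[
|S|\lesssim d^{-1},\qquad|T|\lesssim\kappa^{-1},\qquad|ST|\lesssim d^{-2}.
\]
This is clear in case (B). In case (A) it follows from $|\cosh(x+iy)|^2=\sinh^2x+\cos^2y$ and $|T|\le\eps+|S|$.

By \eqref{alg}, $l_j$ and $\tilde l_j$ are $O(a^{-0.9})$. The linear equations \eqref{sk} for $k,\tilde k$ have determinant $1-\sS^2l_1\tilde l_1$, which is close to $1$. Hence
\[
k=1+O(\kappa^{-1}),\qquad|s|\lesssim|S|,\qquad|s-s_*|\lesssim d^{-2}+d^{-1}a^{-1.8}.
\]
It follows that $f$, $G_\pm$ and the point values of $n_\pm$ are $O((\eta+|X|_t)a^{-0.9})$. Likewise $m_+$, $pm_+-f$, $n_-$ and $pn_--K(0)$ have $\|\cdot\|_a\lesssim\eta+|X|_t$.

Now $\Xi$ is quadratic in these quantities, and $N$ is cubic by \eqref{defs} and \eqref{Nminus}. So $N_\pm(b)=O(\eta_Xa^{-2.7})$. The largest terms in $\|N\|_a$ are a scalar times a product of two transforms, and by \eqref{alg} they carry the factor $a^{-0.9}a^{-0.4}$. The stated bounds follow.
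\end{proof}

\section{Phase 2}\label{S5}

We are in case (A). Let $\mathcal F(X)$ be the right side of \eqref{int} and its tilde with $\beta=\tilde\beta=0$. It is defined separately on each horizontal line, and its value at $t$ depends only on earlier values of $X$. To allow for a captured wave, which does not decay, we use the weaker norm
\[
\|X\|_*=\sup_t|X|_t/g(t),\qquad g(t)=(1+\max(\Re t,0))^{0.9}.
\]
Note that $|z(t)|\lesssim\|X\|_*$.

\begin{lem}\label{lip}
If $|X|_t,|X'|_t\le\eta^{1/2}$ on a horizontal line or left half-line in $D$, then there $\|\mathcal F(X)-\mathcal F(X')\|_*\lesssim\eta^{1/2}\|X-X'\|_*$. Likewise, the derivative $\mathcal F'(X)$ has norm $O(\eta^{1/2})$.
\end{lem}

Assuming the lemma, we prove \eqref{ph2}. We have $X^*=\mathcal F(X^*)-\mathcal C$, where $\mathcal C$ is the contribution of $\beta\chi$ and $\tilde\beta\tilde\chi$. By the definition of $\chi$,
\[
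\|\mathcal C\|_*\lesssim|\beta|\ \text{ on }D,\qquad\|\mathcal C\|_*\lesssim E^{0.99}\ \text{ on }\RR.
\]
Let $X$ be the solution of the reduced system that comes from \eqref{sys}, extended by zero to $t<t_0$. At $X=0$ one computes $s=S$, $N=0$ and $\Xi=0$. Hence $X=\mathcal F(X)-\mathcal E$, where $\mathcal E$ is the linear response to the source $hS\mathbf 1_{t\le t_0}\delta_0$ and its tilde. Since $x_0\le-(1+\alpha^2)v$ and $1.2\pi/4<1$,
\[
\|\mathcal E\|_*\lesssim|t_0|e^{x_0}\le E^{1.2}.
\]

On $(-\infty,t_1]$ we interpolate between the two equations:
\[
X_\lambda=\mathcal F(X_\lambda)-\mathcal C+\lambda(\mathcal C-\mathcal E),\qquad\lambda\in\mathbb C,\quad|\lambda|\le E^{-0.08}.
\]
Since $g(t_1)\sim E^{-0.9}$, Lemma \ref{lip} applies on the ball $\|\cdot-X^*\|_*\le\eta^{1/2}/2g(t_1)$. For small $\eps$ it gives a solution, holomorphic in $\lambda$, with $\|X_\lambda-X^*\|_*\lesssim|\lambda|E^{0.99}$. In particular $|X_1|_t\lesssim\eta$. By the same lemma, $X=X_1$ as long as $|X|_t\le\eta^{1/2}$. So $X$ exists and equals $X_1$ up to time $t_1$. Cauchy's estimate in $\lambda$ now yields
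\begin{equation}\label{exp}
\|X-X^*-V\|_*\lesssim E^{1.07},\qquad\text{where }V=\mathcal F'(X^*)V+\mathcal C.
\end{equation}

The $z$ component of $X^*$ is negligible at $t_1$. Indeed, by the last bound in Lemma \ref{nonlin},
\[
|z^*(t_1)|\lesssim|S(t_1)|+\int_{t_1}^\infty(|\phi|+|\chi|)\,dt=O(E^{1.7}).
\]
The equation for $V$ is linear, so its Neumann series converges on all of $D$. Thus $V$ is holomorphic, with $\|V\|_*\lesssim|\beta|$ on $D$ and $\|V\|_*\lesssim E^{0.99}$ on $\RR$. The function $\phi_V=\phi'(X^*)V$ is $O(\eta^{1/2}a^{-1.05}\|V\|_*)$ on each line. Since $|e^{-i\zeta}|=1/E$ on $\RR$, the $z$ component of $V$ satisfies
\[
\frac{|z_V(t_1)|}E=\Big|\int_{-\infty}^{t_1}e^{-i\zeta}(\beta\chi+\phi_V)\,dt\Big|+o(1)=\Big|\beta+\int_\RR e^{-i\zeta}\phi_V\,dt\Big|+o(1).
\]
In the last step the omitted tail is $O(E^{-0.01}t_1^{-0.05})$. Now move the line of integration to $\Im\zeta\to0$, where $|e^{-i\zeta}|\to1$. This shows that the last integral is $O(\eta^{1/2}|\beta|)$. Together with \eqref{exp} this proves \eqref{ph2}.

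\begin{proof}[Proof of Lemma \ref{lip}]
By Cauchy's estimate, the differences of $s$, $s_*$, $N$, $[\Xi]_j$ and $\phi$ obey the first four bounds of Lemma \ref{nonlin}, with $\eta$ and $\eta_X$ replaced by $\eta^{1/2}|X-X'|_t$. Since $g$ is nondecreasing in $\Re t$, Proposition \ref{duh}(a) gives the claim for $(1-P)K$, and a direct integration gives it for $\theta_j$. For $z$ we use $\int_{-\infty}^ta^{-1.95}g\,dt'\lesssim a(t)^{-0.9}g(t)$. The proof for $\mathcal F'$ is the same.
\end{proof}

\section{Phase 3}\label{S6}

We return to \eqref{sys} in the original frame and shift time so that $t_1$ becomes $0$. Let $a=1+t$, $\sigma=0.55$ and $\Lambda=E^{0.35}$. Since $(t_1+r^2)^{-0.9}\le\Lambda(1+r^2)^{-0.55}$, Phase 2 and \eqref{sk} give, at $t=0$,
\[
\|K\|_{1,1}\lesssim\Lambda,\qquad|s|+|k-1+i\eps|\lesssim e^{-\eps/E}.
\]
Write $K_c=(1-P)K$, and let $\nu_\pm=n_\pm-z/(p+b)$ be its transform.

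\begin{lem}\label{late}
For small $\eps$ the solution is global, and for $t\ge0$
\begin{equation}\label{boot}
|z|+\|K_c\|_a+a^{1/2}\|K_c'\|_a\lesssim\Lambda,\qquad|s|\le\Lambda^3a^{-3},\qquad\big|\partial_t|z|\big|\lesssim\Lambda^3a^{-1.05}.
\end{equation}
\end{lem}

We apply the lemma first. Since $\Lambda^3=E^{1.05}$, it gives \eqref{ph3}. It also gives $m_\pm-z/(p+b)\to0$ for large $p\in\Omega$. Let $u_\infty$ be a weak $H^1$ limit of $e^{-i\arg z}u_\pm$ along a sequence $t\to\infty$. The convergence is locally uniform, so the Weyl functions converge. By Proposition \ref{weyl} and analytic continuation, $u_\infty$ has Weyl function $z_\infty/(p+b)$. So does the standing wave $Q$ with $Q(0)=z_\infty$.

It remains to see that $\Delta=u_\infty-Q$ vanishes. This is a uniqueness statement of Borg-Marchenko type, and it has a short proof. Let $m$ and $m^Q$ be the two solutions of \eqref{xric}. They agree at $x=0$, so subtracting their equations and integrating gives
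\[
\int_0^\infty e^{ipx}\exp\Big(-i\int_x^\infty Q(m+m^Q)\Big)(\Delta-\bar\Delta m^2)\,dx=0.
\]
Since $Q$ decays exponentially, it follows that $|\int_0^\infty e^{ipx}\Delta\,dx|\le C|p|^{-1}\|e^{-x\Im p}\Delta\|_{L^2}$. Plancherel's theorem on a line $\Im p=\text{const}\gg1$ gives $\Delta=0$. This completes Phase 3.

\begin{proof}[Proof of Lemma \ref{late}]
We assume the first bound in \eqref{boot} with a large constant, and improve it. Put $\ell=\Lambda a^{-1.05}$.

While $|s|\le\Lambda$ and $|k-1+i\eps|\le\eps^2$, equation \eqref{sys} gives $2i\dot s=(k^2+O(\Lambda^2))s$ and $|\dot k|\le|s|$. Here $\Lambda\ll\eps$, so $|s|$ decays at least like $e^{-\eps t/2}$. Both conditions therefore persist, and the bound on $s$ follows.

The boundary condition in \eqref{peq} also holds for $K_c$. It gives $|K_c(0)|\lesssim\ell$, and hence $|K_c(r)|\lesssim(1+|r|)\ell$. Thus the point values of $\nu_\pm$ are $O(\ell)$, and
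\[
f=z+O(\ell),\qquad c_\pm=(p+b)\bar z+O(\ell)p+O(\ell).
\]
We have the identity
\[
-2|z|^2n_\pm+\bar z(p+b)n_\pm^2=-\frac{|z|^2z}{p+b}+\bar z(p+b)\nu_\pm^2,
\]
in which the terms linear in $\nu_\pm$ have cancelled. All other terms of $N_\pm$ are cubic and contain a scalar factor which is $O(\ell)$. By \eqref{alg} they are admissible of size $\Lambda^3$. Evaluating at $p=b$, we find
\[
2i\dot z=-(\alpha^2+|z|^2)z+O(\Lambda^2\ell).
\]
This proves the last bound in \eqref{boot}, and improves the bound on $|z|$. After an integration by parts it also shows that
\[
\Gamma(t):=\frac1{2i}\int_0^t\bar z\,dt'=O(\Lambda).
\]

The term $\bar z(p+b)\nu_\pm^2$ decays too slowly for Proposition \ref{duh}(b). We remove it by a normal form, in the spirit of \cite{Sh}. Write
\[
p+b=\mu+p^2\mu_1,\qquad\mu=\frac{b^2(2p+b)^2}{(p+b)^3},\qquad\mu_1=\frac{2(p+b)^2-p^2}{(p+b)^3}.
\]
Both $\mu$ and $\mu_1$ are polynomials in $1/(p+b)$ without constant term. We have $|K_c(0)|\lesssim\ell$ and $\|p\nu_\pm-K_c(0)\|_a\lesssim\Lambda a^{-1/2}$. So by \eqref{alg}, $\mu(p\nu_\pm)^2$ and $\mu_1(p\nu_\pm)^2$ are admissible of size $\Lambda^2$. Omitting the index $\pm$, we obtain
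\[
2i\partial_t\nu=p^2\nu-pK_c(0)+G^c+\bar z\mu\nu^2+F,
\]
where $G^c=O(\ell)$ is the boundary term in \eqref{peq} for $K_c$, and $F$ is admissible of size $\Lambda^3$.

Put $y=\nu/(1+\Gamma\mu\nu)$ and $J=(1+\Gamma\mu\nu)^{-2}$. Both are given by convergent Neumann series. Since $2i\dot\Gamma=\bar z$,
\[
2i\partial_ty=p^2y-pK_c(0)+G^c+\Big[JF-\Gamma\mu J(p\nu)^2+(J-1)(G^c-pK_c(0))\Big].
\]
The bracket is admissible of size $\Lambda^3$. For its last term, note that $J-1$ contains the factor $\Gamma\mu\nu$ and that multiplication by $p\mu$ is bounded.

Let $W$ be the function with transform $y_\pm$. The difference $y-\nu=-\Gamma\mu\nu y$ is a product of three transforms. So $W-K_c$ vanishes at $r=0$ together with its derivative, and by \eqref{alg} it is $O(\Lambda^3)$ in the norm used for $K_c$ in \eqref{boot}. The same bound then holds for $P(W-K_c)$. By \eqref{peq}, $W$ solves the heat equation with a source, including $hs\delta_0$, which is admissible of size $\Lambda^3$. Proposition \ref{duh}(b), applied to $(1-P)W$, gives
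\[
\|K_c\|_a+a^{1/2}\|K_c'\|_a\le C_0\Lambda+O(\Lambda^3),
\]
with $C_0$ independent of the assumed constant. This closes the argument, and completes the proof of Theorem \ref{th1}.
\end{proof}

\section{Phase 1 for complex $q$}\label{S7}

We prove Theorem \ref{th2}. We work in case (B) with $\sigma=0.9$, and write $\beta=\beta(\xi,\kappa)$. The first lemma extends Phase 1 uniformly to the limit $\xi\to0$, in which $b\to1$. Let $\xi=\delta e^{-i\pi/8}$ with $\delta>0$ small. Then $\arg\tilde h$ is near $-3\pi/4$, so $\tilde P=0$. In this section we use the weight $a=1+\delta|\Re t|$ and the norm
\[
|X|'_t=a^{0.9}|z|+|\theta_0|+|\theta_1|+\delta^{-1}\big(\|(1-P)K\|_{a,1}+\|\tilde K\|_{a,1}\big).
\]

\begin{lem}\label{small}
There is $\kappa_1$, independent of $\delta$, such that for $\kappa\ge\kappa_1/\delta$ the modified system has a holomorphic solution on $D$ with $|X|'_t\le1$. Its constant $\beta$ is real analytic in $\kappa$, and equals $\beta(\xi,\kappa)$ for $\kappa$ large.
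\end{lem}

\begin{lem}\label{ode}
The equation
\begin{equation}\label{ric}
\frac{dy}{dZ}=iy+\frac1Z\Big(1-\frac34y^2\Big)
\end{equation}
has no solution in the Hardy space $H^2$ of a half-plane $\Im Z>c>0$.
\end{lem}

We show how the theorem follows. Suppose that $\Theta$ vanishes on a set of positive measure, which we may take to be compact. By \eqref{Theta}, for every large $\kappa$ the function $\beta(\cdot,\kappa)$ vanishes on the corresponding subset of $(\frac12,\infty)$. A holomorphic function which is continuous up to a boundary segment, and vanishes there on a set of positive measure, is identically zero. So for each $\xi\in\Sigma$ we have $\beta(\xi,\kappa)=0$ for all large $\kappa$. By Lemma \ref{small} and analyticity in $\kappa$, the \emph{reduced} system has a solution with $|X|'_t\le1$ on the domain $D$ with $\kappa=\kappa_1/\delta$.

We compute the limit of this solution as $\delta\to0$. Uniformly on $D$, the numbers $b,k,\tilde k$ are $1+O(\delta)$, the numbers $f,G_\pm,2n_\pm(1)$ are $z+O(\delta)$, and
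\[
s=e^{\theta_0}S+O(\delta^2),\qquad\tilde s=e^{-\theta_0}S+O(\delta^2),\qquad\partial_t(e^{-\theta_0}S)=O(\delta^2).
\]
Every term of $\tilde N$ contains two of the factors $\tilde f,\tilde G_\pm,\tilde n_\pm,\tilde s$, so $\tilde N=O(\delta^2)$. As we show in the proof of Lemma \ref{small}, the integral for $\tilde K$ can be taken along a ray on which it converges exponentially. We may therefore freeze $\tilde s$ in it. The resolvent formula at $\lambda=i/2$ gives, in the norm $\|\cdot\|_{1,1}$,
\[
\tilde K=\frac{\tilde h}{\bar\varrho-\tilde h}\,\tilde s\,e^{-\bar\varrho|r|}+O(\delta^2)=-\tfrac12\tilde s\,e^{-\bar\varrho|r|}+O(\delta^2).
\]
Thus, up to $O(\delta^2)$,
\[
\tilde f=\tilde G_+=\tfrac12\tilde s,\qquad\tilde G_-=-\tfrac32\tilde s,\qquad c_+(1)=0,\qquad c_-(1)=2\tilde s.
\]
Also $\tilde c_-(1)=f-G_-=O(\delta)$. Substituting in \eqref{defs}, \eqref{Nminus} and \eqref{theta}, we get
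\[
(N_++N_-)(b)=-\tfrac12z^2\tilde s+O(\delta^2),\qquad[\Xi]_0=z\tilde s+O(\delta^2).
\]
By \eqref{zeq} and $S=i/t$, the function $y=e^{-\theta_0}z$ therefore satisfies
\[
\dot y=i\xi y+t^{-1}\big(1-\tfrac34y^2\big)+O(\delta^2).
\]
In the variable $Z=\xi t$ the domain is the fixed half-plane $\Im Z>\kappa_1\cos\frac\pi8$, and $|y|\lesssim(1+|\Re(e^{i\pi/8}Z)|)^{-0.9}$. By Montel's theorem a subsequence converges, as $\delta\to0$, to a solution of \eqref{ric} in $H^2$. This contradicts Lemma \ref{ode} and proves Theorem \ref{th2}.

\begin{proof}[Proof of Lemma \ref{small}]
We repeat the contraction argument for \eqref{int} in the new norm. Now $\eta=\kappa_1^{-0.05}$ and $\eta_X=\eta+(|X|'_t)^2$. Within distance $1$ of $D$ we have $|S|+|T|\lesssim\delta/(\kappa_1+\delta|\Re t|)$. Each term of $N$, $\tilde N$ and $\Xi$ contains one of $\tilde f,\tilde G_\pm,\tilde n_\pm,\tilde s$, and each of these carries a factor $\delta$. Moreover $s-s_*$ and $([\Xi]_0/2i-T)s_*$ are $O(\delta^2\eta a^{-1.95})$. Hence the first four bounds of Lemma \ref{nonlin} hold with an extra factor $\delta$, as do those for $\tilde s$ and $\tilde N$.

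This factor compensates the loss $\delta^{-1}$ in $s_*/\xi$ and in the integrals for $\theta_j$, $\beta$ and $z$. (Note that $|\chi|\lesssim\delta a^{-2}$.) The integrals for $(1-P)K$ and $\tilde K$ lose nothing. To see this, observe that $t-\tau\in D$ whenever $t\in D$ and $|\arg\tau|\le\pi/8$. By Lemma \ref{heat} and Jordan's lemma we may rotate the first integral to $\arg\tau=\pi/8$ and the second to $\arg\tau=-\pi/8$. On these rays the factors $e^{\pm i\tau/2}$ decay exponentially. Lemma \ref{heat} and $a(t)\le a(t-\tau)+|\tau|$ then bound both integrals by $O(\delta\sup\eta_X)$ in $\|\cdot\|_{a,1}$.

So for large $\kappa_1$ we have a contraction of the ball $\sup|X|'_t\le\eta^{1/2}$, for all $\kappa\ge\kappa_1/\delta$. In the variable $t-i\kappa$, the parameter $\kappa$ enters only through $S$ and $T$. These are holomorphic in $\kappa$, and obey the same bounds for $\kappa$ in a complex neighborhood of $[\kappa_1/\delta,\infty)$. Hence $\beta$ is analytic. For fixed $\delta$ the norms $|\cdot|_t$ and $|\cdot|'_t$ are equivalent. Therefore the solution of Proposition \ref{aux} lies in the present ball when $\kappa$ is large, and the two solutions coincide.
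\end{proof}

\begin{proof}[Proof of Lemma \ref{ode}]
Suppose $y$ is such a solution. Let $\psi_2=\exp(\frac34\int_{-\infty}^Zy\,dZ'/Z')$, with the integral taken along a horizontal line, and let $\psi_1=y\psi_2$. By the Cauchy-Schwarz inequality, $\psi_2$ is bounded and tends to $1$ as $\Im Z\to\infty$. Moreover
\[
Z(\psi_1'-i\psi_1)=\psi_2,\qquad Z\psi_2'=\tfrac34\psi_1.
\]
Since $\psi_1\in H^2$, we can write $\psi_1=\int_0^\infty e^{ixZ}\Psi(x)dx$ with $\Psi\in L^2_{\rm loc}$. In terms of $F=(1-x)\Psi$, extended by zero to $x<0$, the system becomes $(xF')'=-\frac34\Psi$ on $\RR$. Thus $xF'\to0$ as $x\to0$, and
\[
x(1-x)F''+(1-x)F'+\tfrac34F=0\quad\text{on }(0,1).
\]
It follows that $F=C\,{}_2F_1(\nu,-\nu;1;x)$ there, with $\nu=\sqrt3/2$. By Gauss's formula,
\[
F(1^-)=C\,\frac{\sin\pi\nu}{\pi\nu}.
\]
Since $\Psi=F/(1-x)$ is square integrable near $1$ and $\sin\pi\nu\ne0$, we must have $C=0$. Then $\Psi$ vanishes on $(0,1)$, so $\psi_1$ and $\psi_1'$ decay exponentially as $Z\to i\infty$. This forces $\psi_2\to0$, a contradiction.
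\end{proof}

\end{document}
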